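\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[The cubic Dirac-Coulomb equation]{Global regularity for the cubic Dirac-Coulomb equation with small data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that small regular solutions of the $3d$ massive cubic Dirac equation with a Coulomb potential are global and stay small for all times. The result holds for every nonlinearity that conserves the charge locally and for every coupling $|\nu|<\sqrt3/2$. It requires no symmetry, no spectral projection, and no nonresonance or Fermi golden rule condition, although the linear operator has infinitely many eigenvalues and the energy has no sign. The proof uses the charge density of the solution to build an escape function for the linearized equation. This is combined with an almost sharp decay estimate for the Dirac-Coulomb flow away from the thresholds.
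\end{abstract}
\maketitle

\section{Introduction}

One of the main reasons to study the dispersion of the Dirac equation with critical potentials is to solve nonlinear equations for an electron in the field of a nucleus. For the massless Dirac-Coulomb flow, local smoothing and generalized Strichartz estimates were obtained in \cite{cacser}, \cite{cacserzha} and \cite{dan}, where they are applied to a local existence problem. The massive case was taken up by Cacciafesta, Danesi and S\'er\'e \cite{cds}. Their estimates hold on one half of the spectrum, and they identify the eigenvalues that accumulate at the other threshold as the obstacle to going further. We also mention \cite{cdyz} for the massive Aharonov-Bohm model and \cite{gjz} for the attractive Schr\"odinger-Coulomb flow.

For the nonlinear problem the eigenvalues cannot be projected away, since the nonlinearity mixes all spectral subspaces. For the Schr\"odinger equation this does not affect global existence, because the energy of small solutions is coercive. The Dirac energy is indefinite. The positive conserved quantity at our disposal is the charge, which in the cubic case lies a full derivative below the scaling.

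The known global results therefore go through the asymptotic behaviour of the solution. Without a potential, or with a small one, small solutions scatter (see \cite{escveg}, \cite{bejher}, \cite{cacdan}). With a smooth, rapidly decaying potential that has bound states, global solutions are obtained together with their convergence to a standing wave (see \cite{bou}, \cite{boucuc}, \cite{cuctar}). This needs hypotheses on the eigenvalues and on the thresholds, and either a Fermi golden rule or a restriction to a manifold of data. That approach does not apply to the Coulomb problem, whose eigenvalues are infinite in number and highly degenerate.

The aim of this paper is to prove global regularity without determining the asymptotic behaviour. We normalize the mass to $1$ and consider
\begin{equation}\label{nld}
\begin{cases}
i\partial_tu=Hu+\cN(u),\qquad u(t,x):\R_t\times\R^3_x\to\C^4,\\
u(0,x)=u_0(x),
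\end{cases}
\end{equation}
where
\[
H=\D-\frac\nu{|x|},\qquad \D=-i\alpha\cdot\nabla+\beta,\qquad
\beta=\begin{pmatrix}I_2&0\\0&-I_2\end{pmatrix},\quad \alpha_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix},
\]
and $\boldsymbol\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices. We always take $|\nu|<\sqrt3/2$, which covers the nuclear charges $Z\le118$. Then $H$ is self-adjoint with domain $H^1$ (see \cite{thaller}, \cite{els}), and $e^{-itH}$ propagates with speed at most one. The map $\cN:\C^4\to\C^4$ is a homogeneous cubic polynomial in $(u,\bar u)$ such that
\begin{equation}\label{gauge}
\im\jb{u,\cN(u)}_{\C^4}=0\qquad\text{for all }u\in\C^4 .
\end{equation}
Examples are $\pm|u|^2u$, the Soler term $\pm\jb{u,\beta u}\beta u$ and the Thirring term.

\subsection{Preliminaries: partial wave decomposition}
Write $r=|x|$, $\hat x=x/r$ and $\mathbf L=-ix\times\nabla$. The operator $\mathcal K=1+\boldsymbol\sigma\cdot\mathbf L$ on $L^2(\mathbb S^2;\C^2)$ has spectrum $\Z\setminus\{0\}$ and anticommutes with $\boldsymbol\sigma\cdot\hat x$. If $\Pi_l$ is the projection on spherical harmonics of degree $l$, the projection on $\{\mathcal K=-l\}$ is
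\begin{equation}\label{proj}
\Pi_l^-=\frac{l-\boldsymbol\sigma\cdot\mathbf L}{2l+1}\,\Pi_l,\qquad l\ge1 .
\end{equation}
The space $L^2(\R^3;\C^4)$ is the orthogonal sum over $\kappa\in\Z\setminus\{0\}$ of the $H$-invariant subspaces spanned by
\[
\frac1r\begin{pmatrix}Y_1(r)\,\Omega\\-iY_2(r)\,(\boldsymbol\sigma\cdot\hat x)\Omega\end{pmatrix},\qquad \mathcal K\Omega=-\kappa\Omega
\]
(see \cite{thaller}, Section 4.6). On these, the equation $Hu=Eu$ becomes
\begin{equation}\label{radial}
Y'=\Big(\frac{\mathsf A}r+\mathsf B\Big)Y,\qquad \mathsf A=\begin{pmatrix}-\kappa&\nu\\-\nu&\kappa\end{pmatrix},\quad \mathsf B=\begin{pmatrix}0&1+E\\1-E&0\end{pmatrix}.
\end{equation}

\subsection{Main results}

{\bf Functional setting and notations.} The ground state of $H$ behaves like $r^{\sqrt{1-\nu^2}-1}$ at the origin. We fix
\[
1-\sqrt{1-\nu^2}<a<\frac12,\qquad \omega(x)=\max(1,|x|^{-a}),
\]
and for an integer $J$ we set
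\[
\|v\|_{X^J}=\|v\|_{H^1}+\|\omega^{-1}v\|_{L^\infty}+\sum_{|\mu|\le J}\|\min(1,|x|)^J\partial^\mu v\|_{L^2}.
\]
Equation \eqref{nld} determines formally the derivatives $u_j=\partial_t^ju(0)$, starting with $u_1=-i(Hu_0+\cN(u_0))$. We call $u_0$ \emph{regular of order $J$} if $u_0,\dots,u_J\in X^J$, and we then put
\[
[u_0]_J=\sum_{j\le J}\|u_j\|_{X^J}.
\]
These are the usual compatibility conditions, imposed here at the nucleus.

Throughout, $\chi\in C_c^\infty(-2,2)$ is even, takes values in $[0,1]$ and equals $1$ on $[-1,1]$. We write $\chi_y=\chi(|\cdot-y|)$. We denote by $B_y$ the unit cube centred at $y$, and by $\|v\|_{\ell^p}$ the $\ell^p(\Z^3)$ norm of the sequence $\|v\|_{L^2(B_y)}$.

\begin{theorem}[Global regularity for the cubic Dirac-Coulomb equation]\label{main}
Let $|\nu|<\sqrt3/2$, let $\cN$ satisfy \eqref{gauge}, and let $\theta>0$. There exist an integer $J$ and constants $\eps_*,C>0$ with the following property. If $u_0$ is regular of order $J$ and $[u_0]_J\le\eps_*$, then \eqref{nld} has a global solution $u\in C(\R;H^1)\cap C^1(\R;L^2)$, and for all $t\in\R$
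\begin{equation}\label{mainbound}
|u(t,x)|+|\partial_tu(t,x)|\le C[u_0]_J\,\omega(x),\qquad \|u(t)\|_{H^1}\le C[u_0]_J\jb t^\theta .
\end{equation}
On every time interval containing $0$, it is the only solution in $C_tL^2_x$ with $\omega^{-1}u$ bounded.
\end{theorem}

\begin{remark}
The theorem applies to $u_0=\eps\varphi$, for any $\varphi\in H^{2J}(\R^3)$ that vanishes near the origin and any sufficiently small $\eps$. Such $\varphi$ are dense in $L^2$, so almost all of the charge may sit in bound states. The theorem also allows data with the natural singularity at the nucleus. When $\cN=0$ and $\nu\neq0$, the ground state shows that \eqref{mainbound} cannot be improved to a decay estimate, and that $a<1-\sqrt{1-\nu^2}$ is not allowed. At $|\nu|=\sqrt3/2$ the density $|u|^2$ becomes as singular as the Coulomb potential.
\end{remark}

\begin{remark}
The integer $J$ given by the proof is large, and data at the scaling regularity $H^1$ are not covered. We make no claim on the behaviour of $u$ as $t\to\pm\infty$ beyond \eqref{mainbound}.
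\end{remark}

The only decay estimate that we need concerns energies far from $\pm1$.

\begin{theorem}[Decay of the Dirac-Coulomb flow away from the thresholds]\label{disp}
Let $|\nu|<\sqrt3/2$. There is an absolute constant $C_0$ such that, for every $\psi\in C_c^\infty(\R\setminus\{0\})$, all $\lambda\ge\lambda(\psi)$, $t\in\R$ and $y,y'\in\R^3$,
\begin{equation}\label{dispest}
\|\chi_y\,e^{-itH}\psi(H/\lambda)\,\chi_{y'}\|_{H^{-1}\to H^1}\lesssim\lambda^{C_0}\jb t^{-3/2}\log^{C_0}(2+|t|).
\end{equation}
\end{theorem}

\begin{remark}
Let us explain the mechanism. Bounded energies, and so all bound states, are controlled by the charge. What could go wrong is that a wave of high frequency $\lambda$ is amplified without bound by the non-decaying background $|u|^2$. Such a wave moves almost at the speed of light, while the mass keeps the bulk of the charge slower. Hence the wave overtakes each portion of the charge only once. By Theorem \ref{disp}, the intensity of the radiation emitted by the background is dominated, up to logarithms, by the Coulomb potential of this slow charge. We deduce that over any time polynomial in $\lambda$ the amplification is only $\lambda^{o(1)}$. Over longer times the decay in \eqref{dispest} prevails.
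\end{remark}

Several of the tools are classical. The flux of the charge across characteristics is the basis of the one-dimensional theory \cite{del}, \cite{candy}. Interaction functionals with planar weights come from \cite{plaveg}, and exponential weights that are monotone along rays from \cite{doi} and \cite{ali}. The passage from $L^2$ to uniform bounds by slowly varying cutoffs is modelled on \cite{sjo}. The proof of Theorem \ref{disp} uses the second order reduction of \cite{margla}, \cite{bie} and Hostler's summation of the Coulomb Green function \cite{hos}.

\medskip
{\bf Plan of the paper.} Theorem \ref{disp} is proved in Section \ref{seclin}. In Section \ref{secesc} we set up the bootstrap and construct the escape function. Section \ref{secsmooth} contains the main technical step, a smoothing estimate for the linearized equation. Theorem \ref{main} is proved in Section \ref{secfinal}. The appendix collects two estimates on Bessel functions and two estimates near the nucleus.

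\section{The linear flow: proof of Theorem \ref{disp}}\label{seclin}

\subsection{Spectral theory}
Let $|E|\ge2$ and put
\[
l=|\kappa|,\qquad \gamma=\sqrt{l^2-\nu^2},\qquad k=\sqrt{E^2-1},\qquad \eta=-\nu E/k .
\]
The matrices in \eqref{radial} satisfy $\mathsf A^2=\gamma^2$, $\mathsf B^2=-k^2$ and $\mathsf{AB}+\mathsf{BA}=2\eta k$. Hence
\[
\Big(\partial_r-\frac{\mathsf A}r-\mathsf B\Big)\Big(\partial_r+\frac{\mathsf A}r+\mathsf B\Big)=\partial_r^2-\frac{\gamma^2+\mathsf A}{r^2}-\frac{2\eta k}r+k^2 .
\]
Let $b=(\frac\nu{l+\gamma},1)^T$ if $\kappa>0$ and $b=(1,\frac{-\nu}{l+\gamma})^T$ if $\kappa<0$, so that $\mathsf Ab=\gamma b$. Let $F_\gamma(\eta,\cdot)$ be the regular Coulomb wave function, which has amplitude $1$ at infinity (\cite{dlmf}, Chapter 33). The regular solution of \eqref{radial} is then
\begin{equation}\label{eigenf}
Y=\Big(\partial_r+\frac\gamma r+\mathsf B\Big)b\,F_\gamma(\eta,kr).
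\end{equation}
The spectrum is purely absolutely continuous for $|E|>1$ (see \cite{thaller}). The eigenfunctions normalized in energy are those for which $Q(Y):=(E-1)Y_1^2+(E+1)Y_2^2$ tends in modulus to $k/\pi$ as $r\to\infty$. For \eqref{eigenf} we have $Q(Y)\to k^2Q(b)$. So the spectral density is
\[
\frac{Y(r)Y(r')^T}{\pi k|Q(b)|}.
\]

We write $\gamma/r=(\gamma/l)(l/r)$ and recall that $l=-\mathcal K$ on the range of $\Pi_l^-$. It follows that $e^{-itH}\psi(H/\lambda)$ is a finite sum of operators $X_1^*TX_2$ of the following form. Each $X_i$ is one of $1$, $\partial_r+1/r$, $\mathcal K/r$, composed with a constant matrix and possibly with $\boldsymbol\sigma\cdot\hat x$. Thus $X_i$ is local, and it maps $H^1$ to $L^2$ by Hardy's inequality. The operator $T$ has kernel
\begin{equation}\label{T}
\sum_{l\ge1}\Pi_l^-(\hat x,\hat x')\int e^{-itE(k)}m(l,k)\frac{F_\gamma(\eta,kr)F_\gamma(\eta,kr')}{rr'}\,dk,
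\end{equation}
where $E(k)=\pm\sqrt{1+k^2}$, $m$ is supported in $k\sim\lambda$, and $|\partial_l^i\partial_k^jm|\lesssim l^{-i}\lambda^{-j}$.

\subsection{The decay estimate}
In this subsection and in Lemma \ref{lemosc}, $A\lessapprox B$ means $A\lesssim(\lambda\log|t|)^CB$ with an absolute exponent $C$.

\begin{proof}[Proof of Theorem \ref{disp}]
\underline{\emph{Step 1: reductions.}} Since $H+i:H^s\to H^{s-1}$ is invertible for $s=0,1$, we have for nested cutoffs $\phi,\tilde\phi$
\begin{equation}\label{locell}
\|\phi v\|_{H^s}\lesssim\|\tilde\phi Hv\|_{H^{s-1}}+\|\tilde\phi v\|_{H^{s-1}},\qquad s=0,1 .
\end{equation}
So it suffices to prove \eqref{dispest} for the norm $H^1\to H^{-1}$ and all $\psi$. We may assume $|t|\ge\lambda$.

Suppose that $|y'|\ge|t|^3$. Write $\psi(H/\lambda)$ as a superposition of the operators $e^{isH}$. The values $|s|\ge|t|$ contribute $O(t^{-2})$. For the other values, Duhamel's formula and the finite speed of propagation allow us to replace $H$ by $\D$ with an error $O(|t|/|y'|)=O(t^{-2})$. The free dispersive estimate then gives the claim. The case $|y|\ge|t|^3$ follows by taking adjoints. It remains to show that
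\[
\|\chi_yT\chi_{y'}\|_{L^2\to L^2}\lessapprox|t|^{-3/2}\qquad\text{for }|y|,|y'|\le2|t|^3 .
\]

By \cite[33.7.1]{dlmf} we have $|F_\gamma(\eta,\rho)|\lesssim(C\rho/l)^{\gamma+1}$. Since $kr\lesssim t^4$, we may insert the factor $\chi(l/|t|^5)$ in \eqref{T} with a negligible error. After expanding $m$ in a Fourier series in $k/\lambda$, we may also assume that $m=m(l)\phi(k/\lambda)$ with $\phi\in C_c^\infty(0,\infty)$.

\underline{\emph{Step 2: an integral representation.}} Put $j_\gamma(z)=J_{2\gamma+1}(z)/z$ and $s(\xi)=\sqrt{\xi^2+2\xi}$. The product $F_\gamma(\eta,kr)F_\gamma(\eta,kr')$ is $k$ times the imaginary part of the outgoing radial Green function. Formula 6.669.4 of \cite{gr}, continued to real $k$ as in \cite{hos}, gives
\begin{multline}\label{green}
\frac{F_\gamma(\eta,kr)F_\gamma(\eta,kr')}{rr'}\\
=2k^2\im\Big[e^{-i\pi(\gamma+\frac12)}\int_0^\infty\Big(1+\frac2\xi\Big)^{-i\eta}e^{ik(r+r')(1+\xi)}j_\gamma\big(2k\sqrt{rr'}s(\xi)\big)\,d\xi\Big].
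\end{multline}
As $t$ may have either sign, it is enough to treat the bracket without taking its imaginary part.

We have $|j_\gamma(z)|\lesssim z^{-4/3}$ uniformly in $\gamma$ (see \cite{lan}), and $|\Pi_l^-(\hat x,\hat x')|\lesssim l$. Inserting $\chi(\xi/t^{36})$ in the integral therefore changes the kernel by $\lessapprox t^{10}\,t^{-12}(rr')^{-2/3}$. This is acceptable, because $r^{-2/3}\in L^2_{loc}(\R^3)$. Next we use Lemma \ref{lemorder} with $\Sigma=t^{48}$ to replace $j_\gamma(z)$ by $\int\mu(l,\varsigma)j_l(e^\varsigma z)\,d\varsigma$. The error in the kernel is $\lessapprox t^{10}\,t^{36}\,t^{-48}$.

\underline{\emph{Step 3: the sum over $l$.}} Let $\vartheta$ be the angle between $x$ and $x'$. We use the Neumann series (see \cite{hos})
\[
\sum_{l\ge0}(-1)^l\,\Pi_l(\hat x,\hat x')\,j_l(z)=\frac1{8\pi}J_0\big(z\cos\tfrac\vartheta2\big).
\]
It shows that the remaining kernel is a constant multiple of
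\[
\lambda^2\int\mathcal M_\varsigma\Big[I\big(r+r',\,2e^\varsigma\sqrt{rr'}\cos\tfrac\vartheta2\big)\Big]d\varsigma .
\]
Here $I$ is the integral in Lemma \ref{lemosc}, and
\[
\mathcal M_\varsigma=\sum_{l\ge1}\chi(l/|t|^5)\,m(l)\,e^{i\pi(l-\gamma)}\mu(l,\varsigma)\,\Pi_l^-
\]
acts in the variable $\hat x$.

A multiplier $\sum c(l)\Pi_l$, where $c$ is a symbol of order zero supported in a dyadic interval, is bounded on $L^\infty(\mathbb S^2)$ uniformly in the interval (\cite{daixu}, Section 2.6). By \eqref{proj} and Bernstein's inequality, the same holds with $\Pi_l^-$ in place of $\Pi_l$. There are $O(\log|t|)$ dyadic intervals, so Lemma \ref{lemorder} gives $\int\|\mathcal M_\varsigma\|_{L^\infty\to L^\infty}d\varsigma\lessapprox1$. Finally $|I|\lessapprox|t|^{-3/2}$ by Lemma \ref{lemosc}.
\end{proof}

For $0\le\sigma\le1$, the retarded inverse of $i\partial_t+i\sigma-H$ is
\[
R_\sigma f(t)=-i\int_{-\infty}^te^{-(t-s)(iH+\sigma)}f(s)\,ds .
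\]

\begin{corollary}\label{cor}
Let $\psi\in C_c^\infty(\R\setminus\{0\})$, let $\lambda$ be large, and let $K_\sigma(t)$ be the convolution kernel of $\psi(i\partial_t/\lambda)R_\sigma$. For an absolute integer $C_1$,
\begin{gather}
\|\one_{B_y}K_0(t)\one_{B_{y'}}\|_{L^2\to L^2}\lesssim\lambda^{C_1}\jb t^{-\frac32}\log^{C_0}(2+|t|)\Big\langle\frac{y-y'}{\jb t}\Big\rangle^{-12},\label{K1}\\
\|\omega K_0(t)\omega\|_{\ell^{8/7}\to\ell^8}\lesssim\lambda^{C_1}\jb t^{-\frac{11}{10}},\label{K2}\\
\|\omega(K_\sigma-K_0)(t)\omega\|_{\ell^{8/7}\to\ell^8}\lesssim\lambda^{C_1}\jb t^{-\frac{11}{10}}\min(1,\sigma\jb t),\label{K3}\\
\|\omega K_0*f\|_{L^\infty_tL^2_x}+\|K_0*f\|_{L^2_t\ell^\infty}\lesssim\lambda^{C_1}\|f\|_{L^1_tL^2_x}.\label{K4}
\end{gather}
\end{corollary}

\begin{proof}
Take $\tilde\psi\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ near the support of $\psi$. The operator $\psi(E/\lambda)(1-\tilde\psi(H/\lambda))(E+i\sigma-H)^{-1}$ is a smooth function of $(E,\sigma)$ with values in $\mathcal L(H^{-1/2},H^{1/2})$. So this part of $K_\sigma$ and its $\sigma$-derivative decay rapidly in $t$. Since $\omega$ maps $H^{1/2}$ to $L^2$, it satisfies \eqref{K2}--\eqref{K4}, and \eqref{K1} without the last factor.

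The other part is a mollification in time of $-i\one_{t>0}e^{-\sigma t}e^{-itH}\tilde\psi(H/\lambda)$. Theorem \ref{disp} bounds it from $\ell^1$ to $\ell^\infty$, with the weights $\omega$. Interpolating with the $L^2$ bound gives the rate $\jb t^{-9/8}$, up to logarithms, from $\ell^{8/7}$ to $\ell^8$. This proves \eqref{K2} and \eqref{K3}. The $TT^*$ argument and Minkowski's inequality give \eqref{K4}. Lastly, if $|y-y'|\ge10\jb t$, the left side of \eqref{K1} is $O(|y-y'|^{-14})$ by finite speed of propagation.
\end{proof}

\section{The charge as an escape function}\label{secesc}

\subsection{Preliminaries}
Let $r_0\le1/8$ be the radius given by Lemma \ref{lemres}. We fix the integers
\begin{gather*}
K=10(C_1+1),\qquad M\ge\max\big(300K+4,\ 20C_0+24,\ 1/\theta\big),\\
M'=M+C_1+1,\qquad N=3M'+10 .
\end{gather*}
We shall work with the truncated and forced equation
\begin{equation}\label{reg}
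(i\partial_t-H)u=c_\delta\,\cN(u)+f,\qquad u=0\ \text{ for }t\le-1,
\end{equation}
where $c_\delta(t,x)=\chi(\delta t)(1-\chi(|x|/\delta))$ and $0<\delta<r_0/100$. The source $f$ is supported in $-1\le t\le0$. We assume that it is of class $C^{2N}$ in time with values in $L^2\cap\omega^3L^\infty\cap H^{2N}(|x|>\rho)$ for every $\rho>0$. We denote by $\|f\|_*$ the corresponding norm with $\rho=r_0/32$.

The local theory for \eqref{reg} is standard. Functions in the domain of the power $H^{N+1}$ have $N+1$ derivatives in $L^2$ away from the origin, and by ellipticity so does $R_0f$. Hence $v\mapsto c_\delta\cN(R_0f+v)$ is a smooth map of this domain to itself, and it satisfies tame estimates. So \eqref{reg} has a solution with $\partial_t^ju\in C_tH^1_x$ for $j\le N$. It depends continuously on $f$, and it exists as long as $\omega^{-1}u$ stays bounded.

By \eqref{gauge}, the current $\mathbf j[u]=\jb{u,\alpha u}$ satisfies
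\begin{equation}\label{charge}
\partial_t|u|^2+\operatorname{div}\mathbf j[u]=2\im\jb{u,f},\qquad\text{so that}\qquad\|u\|_{L^\infty_tL^2_x}\lesssim\|f\|_* .
\end{equation}

All frequency decompositions are taken in time. We set $P_{\le\lambda}=\chi(i\partial_t/\lambda)$, $P_1=P_{\le1}$, and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for dyadic $\lambda\ge2$. From now on $u_\lambda=P_\lambda u$, and $u_{\le\lambda}$, $u_{>\lambda}$ are defined in the same way.

For $z=(t,x)\in\R^4$ put
\[
\varrho_z(z')=\jb{(z'-z)/R}^{-20},\qquad v^\sharp(z)=\|\varrho_zv\|_{L^2(\R^4)},
\]
where $R$ is a large absolute constant. We call a positive function $m$ \emph{temperate} if $m(z)\lesssim\jb{z-z'}^{40}m(z')$. The quantity that we propagate is
\[
\|u\|_S=\sup_{\lambda\ge1}\lambda^N\|(u_\lambda)^\sharp\|_{L^\infty}.
\]
It is a uniformly local norm, so it does not see the radiation that accumulates far away.

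\begin{proposition}\label{boot}
There exist $\eps_0,C>0$, independent of $\delta$, with the following property. If $u$ is a global solution of \eqref{reg} and $\|u\|_S,\|f\|_*\le\eps\le\eps_0$, then
\[
\|u\|_S\le C(\|f\|_*+\eps^3).
\]
\end{proposition}

Its hypotheses are in force until the end of Subsection \ref{subboot}. No constant depends on $\delta$ or $\eps$.

\subsection{Local bounds}
Let $\zeta(x)=1-\chi(8|x|/r_0)$, and define
\[
U_z=\varrho_z\zeta u,\qquad w(z)=\|U_z\|_{H^4(\R^4)}+\eps\jb x^{-2}.
\]
The weight $w$ is temperate.

\begin{lemma}\label{lemloc}
We have
\begin{gather}
\sup_{t,y}\|\partial_t^ju(t)\|_{H^1(B_y)}\lesssim\eps\quad(j\le N-2),\qquad \sup_z\|U_z\|_{H^{N-1}}\lesssim\eps,\label{loc1}\\
|u|+|\partial_tu|\lesssim\omega w,\qquad |\nabla u|\lesssim w\ \text{ for }|x|\ge r_0/4,\label{loc2}\\
\|w\|_{L^\infty}+\|w\|_{L^\infty_tL_x^{15/7}}\lesssim\eps .\label{loc3}
\end{gather}
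\end{lemma}

\begin{proof}
Bernstein's inequality in time gives $\|\partial_t^ju\|_{L^\infty_t\ell^\infty}\lesssim\eps$ for $j\le N-1$. Let $X(t)=\sum_{j\le N-2}\sup_y\|\partial_t^ju(t)\|_{H^1(B_y)}$. The equation, \eqref{locell} and the embedding $H^1\subset L^6$ give $X\lesssim\eps+X^3$. Since $X$ is continuous and vanishes for $t\le-1$, we get $X\lesssim\eps$.

Next let $X'(t)=\|\omega^{-1}(u,\partial_tu)(t)\|_{L^\infty}$. Note that $\omega\in L^6_{loc}$. Lemma \ref{lempoint} shows that $X'$ is finite and continuous, and that $X'\lesssim\eps+(X')^3$. Hence $X'\lesssim\eps$.

On $\R^4$ we have the elliptic estimate
\begin{equation}\label{ell4}
\|v\|_{H^{j+1}}\lesssim\|\partial_t^{j+1}v\|_{L^2}+\|(\partial_t+\alpha\cdot\nabla)v\|_{H^j}+\|v\|_{H^j}.
\end{equation}
We apply it inductively with cutoffs, together with Moser's product estimate. This shows that $u$ is $O(\eps)$ in $H^{N-1}$, uniformly locally in $\{|x|>r_0/16\}$, and proves \eqref{loc1}. Then \eqref{loc2} follows from $X'\lesssim\eps$ and $H^4(\R^4)\subset C^1$. Finally $\|U_z\|_{H^4}\lesssim u^\sharp(z)^{14/15}\|U_z\|_{H^{60}}^{1/15}$, and $\|u^\sharp\|_{L^\infty_tL^2_x}\lesssim\eps$ by \eqref{charge}. This gives \eqref{loc3}.
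\end{proof}

\subsection{The flux of the charge}
We add a static term to the charge density. For $n\in\mathbb S^2$ we put $\pi_n^\pm=\frac12(1\pm\alpha\cdot n)$ and
\[
\rho=|u|^2+\eps^2\jb x^{-4},\qquad e_n=\rho-n\cdot\mathbf j[u]=2|\pi_n^-u|^2+\eps^2\jb x^{-4}.
\]
Thus $e_n$ is the flux through the null planes $t-x\cdot n=\text{const}$. We also set
\[
E_n=(\varrho_0^2*e_n)^{1/2},\qquad f^\flat(z)=\|\varrho_z\zeta f\|_{H^M},\qquad Z=(\partial_t^Mu_{>\lambda_1})^\sharp .
\]
Here $\lambda_1$ is a fixed dyadic number above which Corollary \ref{cor} applies to $P_\lambda$, and convolutions are taken in $\R^4$. Note that $E_n\gtrsim\eps\jb x^{-2}$ and $\|f^\flat(t)\|_{L^2\cap L^\infty}\lesssim\eps\jb t^{-5}$.

The next lemma says that the flux in any one direction controls the whole spinor. This is where the positivity of the mass is used.

\begin{lemma}\label{lemflux}
For all $n\in\mathbb S^2$ and $A\ge1$,
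\begin{equation}\label{flux1}
w\lesssim A^5(E_n+f^\flat)+A^{4-M}\min(Z,\eps).
\end{equation}
Moreover, if $Q_z\subset\R^4$ is the unit cube centred at $z$, then
\begin{equation}\label{flux2}
\|\partial_t^j(c_\delta\cN(u))\|_{L^2(Q_z)}\lesssim\eps\,(E_n+f^\flat)^2(z),\qquad j\le M'.
\end{equation}
\end{lemma}

\begin{proof}
The function $U=U_z$ solves
\begin{equation}\label{Ueq}
\Big(i\partial_t-\D+\frac\nu{|x|}\Big)U=\mathcal AU+\varrho_z\zeta f+i\varrho_z(\alpha\cdot\nabla\zeta)u .
\end{equation}
The real-linear coefficient $\mathcal A$ collects the nonlinearity and the derivatives of $\varrho_z$. By the proof of Lemma \ref{lemloc}, we may take $\|\mathcal A\|_{C^M}\lesssim1$ and $\|\mathcal A\|_{C^1}\le C\eps^2+C'/R$, with $C'$ absolute. The last two terms in \eqref{Ueq} are $O(E_n(z)+f^\flat(z))$ in $H^M$.

Let $\D_\perp=\D+i(\alpha\cdot n)(n\cdot\nabla)$. This operator anticommutes with $\alpha\cdot n$, and $\D_\perp^2\ge1$. Applying $\pi_n^-$ to the left side of \eqref{Ueq} gives
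\[
\Big(i\partial_t-in\cdot\nabla+\frac\nu{|x|}\Big)\pi_n^-U-\D_\perp\pi_n^+U .
\]
Therefore, for $R$ large and $\eps$ small,
\[
\|\pi_n^+U\|_{H^{-1}}\le\|\D_\perp\pi_n^+U\|_{H^{-1}}\le C(E_n+f^\flat)(z)+\tfrac12\|U\|_{H^{-1}}.
\]
We conclude that $\|U\|_{H^{-1}}\lesssim(E_n+f^\flat)(z)$.

Next, \eqref{ell4} and \eqref{Ueq} give $\|U\|_{H^M}\lesssim(Z+E_n+f^\flat)(z)+\|U\|_{H^{M-1}}$. By interpolation the last term can be dropped. We also know that $\|U\|_{H^M}\lesssim\eps$. Now \eqref{flux1} follows from $\|U\|_{H^4}\lesssim A^5\|U\|_{H^{-1}}+A^{4-M}\|U\|_{H^M}$.

If $|x|\ge2$, the left side of \eqref{flux2} is $\lesssim\|U\|_{H^{M'}}^3\le\|U\|_{H^{-1}}^2\|U\|_{H^{3M'+2}}$, and we use \eqref{loc1}. If $|x|\le2$, it is $\lesssim\eps^3\lesssim\eps E_n^2$, again by \eqref{loc1}.
\end{proof}

\begin{proposition}[Escape function]\label{escape}
Let $\lambda$ be large, $\tau=\lambda^K$ and $n\in\mathbb S^2$. There exist a Lipschitz function $g_n$ and a temperate weight $W_n$ on $\R^4$ such that
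\begin{gather}
|g_n|+W_n\lesssim(\log\lambda)^{1/2},\qquad w^2\lesssim W_n+\tau^{-3/2},\label{esc1}\\
-(\partial_t+n\cdot\nabla)g_n\ge W_n-\tau^{-3/2},\qquad|\nabla_xg_n|\lesssim\lambda^{1/10}W_n+\tau^{-1}.\label{esc2}
\end{gather}
\end{proposition}

\begin{proof}
\underline{\emph{Step 1: the radiation.}} We write
\[
\partial_t^Mu_{>\lambda_1}=\sum_{\mu>\lambda_1}\partial_t^{M-M'}P_\mu R_0\,\partial_t^{M'}(c_\delta\cN(u)+f).
\]
Since $M'-M>C_1$, the bounds of Corollary \ref{cor} can be summed over $\mu$. We use \eqref{K4} for $f$, and \eqref{K1} together with \eqref{flux2} for the nonlinearity. The result is
\[
Z(z)\lesssim h(t)+\sum_{\ell\ge1\text{ dyadic}}\log^{C_0}(2\ell)\,\ell^{1/2}S_\ell(z),\qquad S_\ell:=\ell^{-2}\jb{\cdot/\ell}^{-12}*e_n .
\]
Here $h$ contains the contributions of $f$ and $f^\flat$. We may take it temperate, with $h\ge\eps\jb t^{-1}$ and $\|h\|_{L^2\cap L^\infty}\lesssim\eps$. Conservation of charge gives $S_\ell\lesssim1/\ell$. Therefore
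\[
Z^2\lesssim h^2+(\log\tau)^{2C_0+1}\sum_{\ell\le\tau^2}S_\ell+\tau^{-3/2}.
\]
We insert this in \eqref{flux1} with $A=(\log\tau)^{1/20}$. Since $E_n^2\lesssim S_1$ and $M\ge20C_0+24$, we obtain
\begin{equation}\label{dom}
w^2\lesssim d_1h^2+\sum_{\ell\le\tau^2}d_\ell S_\ell+\tau^{-3/2},
\end{equation}
where $d_1=(\log\tau)^{1/2}$ and $d_\ell=1/\log\tau$ for $\ell\ge2$. In particular $\sum_{\ell\le\tau^2}d_\ell\lesssim(\log\lambda)^{1/2}$.

\underline{\emph{Step 2: construction.}} For dyadic $\ell\le\tau^2$ put $\phi_\ell(t)=\ell^{-1}\jb{t/\ell}^{-4}$ and
\[
\Psi_\ell=-\phi_\ell(t)\jb{x/\tau^2}^{-4}\int_0^{x\cdot n/\ell}\jb s^{-4}ds,\qquad
\Theta_\ell=\ell^{-1}\phi_\ell(t)\jb{x/\tau^2}^{-4}\jb{x\cdot n/\ell}^{-4}.
\]
Then $\nabla\Psi_\ell=-n\Theta_\ell+O(\tau^{-2}\phi_\ell)$, $|\Psi_\ell*\rho|\lesssim1$ and $S_\ell\lesssim\Theta_\ell*e_n\lesssim1$. By \eqref{charge},
\[
(\partial_t+n\cdot\nabla)\rho=\operatorname{div}(n\rho-\mathbf j[u])+2\im\jb{u,f}.
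\]
Consequently
\[
-(\partial_t+n\cdot\nabla)(\Psi_\ell*\rho)\ge\Theta_\ell*e_n-C\tau^{-2}-C\phi_\ell(t).
\]
We define
\begin{gather*}
g_n=\sum_{\ell\le\tau^2}d_\ell\Big(\Psi_\ell*\rho-C\int_{-\infty}^t\phi_\ell\Big)-d_1\int_{-\infty}^th^2,\qquad
W_n=d_1h^2+\sum_{\ell\le\tau^2}d_\ell\,\Theta_\ell*e_n .
\end{gather*}
Together with \eqref{dom}, this gives \eqref{esc1} and the first inequality in \eqref{esc2}.

\underline{\emph{Step 3: the gradient.}} Since $\rho\lesssim\omega^2w^2$ and $\omega^2$ is locally integrable, we have $|\nabla\Psi_\ell*\rho|\lesssim\Theta_\ell*w^2+\tau^{-2}$. Now use \eqref{flux1} with $A=\lambda^{1/100}$. Because $M\ge300K+4$, it gives
\[
w^2\lesssim\lambda^{1/10}\big(E_n^2+(f^\flat)^2\big)+\tau^{-6}.
\]
We have $\Theta_\ell*E_n^2\lesssim\Theta_\ell*e_n$, $\Theta_\ell*(f^\flat)^2\lesssim h^2$ and $\|\Theta_\ell\|_{L^1}\lesssim\tau^4$. Summing over $\ell$ proves the second inequality in \eqref{esc2}.
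\end{proof}

\section{Local smoothing for the linearized equation}\label{secsmooth}

In this section and the next, $\|\cdot\|$ is the norm of $L^2(\R^4)$. The perturbation $L$ below is not assumed to be symmetric.

\begin{proposition}\label{smooth}
Let $\lambda$ be large, $\tau=\lambda^K$ and $\sigma=1/\tau$. Let $L(t,x)$ be real-linear maps of $\C^4$ such that $|L|\lesssim\omega^2w^2$ everywhere and $|\nabla_{t,x}L|\lesssim w^2$ for $|x|\ge r_0/4$. Suppose that $v\in L^2_tH^1_x$ has time frequencies in $\lambda/4\le|E|\le4\lambda$, and that
\[
(i\partial_t+i\sigma-H)v=Lv+F .
\]
Then $\|\omega wv\|\lesssim\lambda^{1/2}\|(\omega w)^{-1}F\|$.
\end{proposition}

\begin{proof}
Put
\[
m=w+\jb x^{-1}+\tau^{-3/4},\qquad X=\|\omega mv\|,\qquad\Phi=\|(\omega m)^{-1}F\| .
\]
We write $\mathcal E$ for any quantity that is $O(\lambda^{-1/10}X^2+\lambda^{1/2}\Phi^2)$. It is enough to prove that $X^2\le\lambda^{o(1)}\mathcal E$.

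\underline{\emph{Step 1: decomposition in directions.}} Choose $O(\lambda^{1/2})$ points $n\in\mathbb S^2$ and real bump functions $\varphi_n$ on $\R^3$, adapted to boundedly overlapping balls of radius $\sim\lambda^{-1/4}$ around them. We require $\sum\varphi_n^2\le1$, with equality within distance $\lambda^{-1/4}$ of $\mathbb S^2$. Let $\psi\in C_c^\infty(\R\setminus\{0\};[0,1])$ be even and equal to $1$ for $1/8\le|E|\le8$. Let $T_n$ multiply $e^{i(x\cdot\xi-tE)}$ by $\psi(E/\lambda)\varphi_n(\xi/E)$.

The kernel of $T_n$ is real, bounded in $L^1$, and rapidly decaying beyond the scale $\lambda^{-3/4}$. By decomposing into unit cubes, one sees that a multiplier whose symbol has bounded derivatives is bounded on $L^2$ with any temperate weight. The same is true for symbols with values in $\ell^2$. Hence, for any $\mathsf v$,
\begin{equation}\label{sq}
\sum_n\|m^{\pm1}T_n\mathsf v\|^2\lesssim\|m^{\pm1}\mathsf v\|^2 .
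\end{equation}
Moreover, if $\mathcal A$ is real-linear and $|\nabla_{t,x}\mathcal A|\lesssim m^2$, then
\begin{equation}\label{comm}
\|m^{-1}[T_n,\mathcal A]\mathsf v\|\lesssim\lambda^{-3/4}\|m\mathsf v\| .
\end{equation}
Between two sets at a fixed positive distance, $T_n$ is $O(\lambda^{-\infty})$. Since $m\ge\tau^{-3/4}$, such terms can always be included in $\mathcal E$.

Let $v_n=T_n(\zeta v)$, and let $\tilde H$ be $H$ with the potential smoothed out in $|x|<r_0/8$. Then $(i\partial_t+i\sigma-\tilde H)(\zeta v)=G$, where $G=\zeta(Lv+F)+i(\alpha\cdot\nabla\zeta)v$. It follows that
\[
(i\partial_t+i\sigma-\tilde H)v_n=G_n:=T_nG+[T_n,\tilde H]\zeta v,\qquad\|m^{-1}G\|+\|m^{-1}G_n\|\lesssim X+\Phi .
\]
For $|E|\sim\lambda$, the matrix $(E-\alpha\cdot\xi)^{-1}$ is $O(\lambda^{-3/4})$ wherever $\sum\varphi_n^2(\xi/E)\neq1$. Therefore
\begin{equation}\label{ellpart}
\Big\|m\Big(\zeta v-\sum_nT_nv_n\Big)\Big\|\lesssim\lambda^{-3/4}(X+\Phi).
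\end{equation}
Next put $\widetilde W_n=W_n+\jb{x\cdot n}^{-2}+\sigma$. The identity $1-\alpha\cdot n=\alpha\cdot(\xi/E-n)+E^{-1}(E-\alpha\cdot\xi)$ gives
\begin{equation}\label{polar}
\|\widetilde W_n^{1/2}\pi_n^-v_n\|\lesssim\lambda^{-1/4}\|\widetilde W_n^{1/2}v_n\|+\lambda^{-1+o(1)}(X+\Phi).
\end{equation}

\underline{\emph{Step 2: the weights.}} Let $\chi_1,\chi_2,\chi_3$ be smooth nondecreasing functions of $|x|$. They rise from $0$ to $1$ on $[r_0,2r_0]$, $[6r_0,7r_0]$ and $[7r_0,8r_0]$ respectively. For a large constant $A$ set
\[
\Gamma_n=-\big(\chi_1+(\log\lambda)^{3/4}\chi_2\big)\arctan(x\cdot n)+A\chi_3\,g_n .
\]
Then $e^{|\Gamma_n|}\le\lambda^{o(1)}$ everywhere, $|\Gamma_n|\le\pi/2$ for $|x|\le6r_0$, and $\Gamma_n=0$ for $|x|\le r_0$.

We have $(n\cdot\nabla\chi_i)\arctan(x\cdot n)\ge0$. By \eqref{esc1}, the term $Ag_n\nabla\chi_3$ is dominated by $(\log\lambda)^{3/4}\chi_2\jb{x\cdot n}^{-2}$ when $\lambda$ is large. So \eqref{esc2} yields $|\nabla_x\Gamma_n|\lesssim A\lambda^{1/10}\widetilde W_n$ and
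\[
-(\partial_t+n\cdot\nabla)\Gamma_n+2\sigma\ge\chi_1\jb{x\cdot n}^{-2}+A\chi_3W_n+\sigma=:\Upsilon_n .
\]
Define
\[
\mathcal I=\sum_n\int e^{\Gamma_n}\Upsilon_n|v_n|^2\,dtdx .
\]

\underline{\emph{Step 3: $\mathcal I$ controls $v$.}} On $2r_0\le|x|\le5r_0$ we have $e^{\Gamma_n}\Upsilon_n\gtrsim1$. By \eqref{ellpart} it follows that $\|\one_{3r_0\le|x|\le4r_0}v\|^2\lesssim\mathcal I+\mathcal E$. Now cut $v$ off in this annulus, take the Fourier transform in time, and apply \eqref{interior} with $z=E+i\sigma$. The term $Lv$ is absorbed because $|L|\lesssim\eps^2\omega^2$. We get
\begin{equation}\label{in}
\|\one_{|x|\le3r_0}\,\omega v\|^2\lesssim\mathcal I+\mathcal E,
\end{equation}
and the constant in front of $\mathcal I$ does not depend on $\lambda$ or $A$.

For $|x|\ge2r_0$ we have $m^2\lesssim\Upsilon_n$, by \eqref{esc1}. Using \eqref{sq} and \eqref{ellpart} once more, we conclude that
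\begin{equation}\label{control}
X^2\le\lambda^{o(1)}(\mathcal I+\mathcal E),\qquad\sum_n\|\widetilde W_n^{1/2}v_n\|^2\le\lambda^{o(1)}(\mathcal I+X^2).
\end{equation}

\underline{\emph{Step 4: the estimate of $\mathcal I$.}} We multiply the identity
\[
\partial_t|v_n|^2+\operatorname{div}\mathbf j[v_n]+2\sigma|v_n|^2=2\im\jb{v_n,G_n}
\]
by $e^{\Gamma_n}-1$, integrate over $\R^4$ and sum over $n$. We then add the identity $2\sigma\|v\|^2=2\im\int\jb{v,Lv+F}$. Since $\sum\|v_n\|^2\le\|v\|^2$, we obtain
\begin{multline}\label{energy}
\mathcal I\le\sum_n\int e^{\Gamma_n}|\nabla_x\Gamma_n|\,\big|\mathbf j[v_n]-n|v_n|^2\big|\\
+2\im\int\Big(\jb{v,Lv+F}+\sum_n(e^{\Gamma_n}-1)\jb{v_n,G_n}\Big).
\end{multline}
We have $|\mathbf j[v_n]-n|v_n|^2|\lesssim|\pi_n^-v_n||v_n|$. By \eqref{polar} and \eqref{control}, the first sum is at most $\lambda^{-1/10}\mathcal I+\mathcal E$. By \eqref{sq}, the terms that contain $F$ are bounded by $\lambda^{o(1)}X\Phi=\mathcal E$. By \eqref{comm}, the commutators contribute $\lambda^{1/2-3/4+o(1)}X^2=\mathcal E$.

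It remains to treat $L$. Let $L'$ be $L$ times a smooth cutoff that vanishes for $|x|\le r_0/2$ and equals $1$ for $|x|\ge3r_0/4$. On the support of $\Gamma_n$, what is left of $G_n$ may be replaced by $T_n(L'\zeta v)$, and then by $L'v_n$ thanks to \eqref{comm}. Moreover, \eqref{comm} and \eqref{ellpart} give
\[
\sum_n\int\jb{v_n,L'v_n}=\int\jb{v,L'v}+\mathcal E .
\]
Hence the second line of \eqref{energy} equals
\[
2\im\int\jb{v,(L-L')v}+2\im\sum_n\int e^{\Gamma_n}\jb{v_n,L'v_n}+\mathcal E .
\]
The first term is $\lesssim\eps^2\mathcal I+\mathcal E$ by \eqref{in}. The same bound holds for the part of the sum where $|x|\le2r_0$, because $e^{\Gamma_n}\lesssim1$ there. For $2r_0\le|x|\le8r_0$ we have $|L'|\lesssim\eps^2\Upsilon_n$. For $|x|\ge8r_0$, \eqref{esc1} gives $|L'|\le\Upsilon_n/8$, once $A$ and then $\lambda$ are large.

So $\mathcal I\le\frac12\mathcal I+\mathcal E$ for small $\eps$, and \eqref{control} completes the proof.
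\end{proof}

\section{Global regularity: proof of Theorem \ref{main}}\label{secfinal}

\subsection{The a priori estimate (proof of Proposition \ref{boot})}\label{subboot}
For bounded $\lambda$ the required estimate on $u_\lambda$ follows from \eqref{charge}. Let then $\lambda$ be large, and put $\tau=\lambda^K$, $\sigma=1/\tau$ and $\Lambda=\lambda/64$. Let $K_\sigma$ be as in Corollary \ref{cor}, with $\psi=1$ on $1/4\le|E|\le4$. Define
\[
b_\lambda=\sup_{|I|=\lambda^K}\|\omega wu_\lambda\|_{L^2(I\times\R^3)},\qquad\tilde b_\lambda=\sum_{\lambda/4\le\mu\le4\lambda}b_\mu,\qquad\tilde u_\lambda=\sum_{\lambda/4\le\mu\le4\lambda}u_\mu,
\]
where $I$ runs over time intervals. By \eqref{charge} and Lemma \ref{lemloc}, $b_\mu\lesssim\eps^2\mu^{K/2}$ for all $\mu$.

\underline{\emph{Step 1: paralinearization.}} Let $L=(P_{\le\Lambda}c_\delta)\,\cN'(u_{\le\Lambda})$, where $\cN'$ is the real differential. By \eqref{loc2}, $L$ satisfies the hypotheses of Proposition \ref{smooth}, and also $|\partial_tL|\lesssim\omega^2w^2$. Looking at the frequency supports, we find
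\[
P_\lambda(c_\delta\cN(u))=G+G',\qquad G=P_\lambda(L\tilde u_\lambda).
\]
Each term of $G'$ contains either $P_{>\Lambda}c_\delta=O(\lambda^{-2N})$ or at least two factors $u_{>\Lambda}$. By Lemma \ref{lemloc},
\[
\|u_{>\Lambda}(t)\|_{L^6(B_y)}\lesssim\min\big(\eps\lambda^{2-N},w(t,y)\big),\qquad\|u_{\le\Lambda}(t)\|_{L^6(B_y)}\lesssim w(t,y).
\]
Thus $\|G'(t)\|_{L^2(B_y)}\lesssim(\eps\lambda^{2-N})^{9/8}w(t,y)^{15/8}$, which is summable to the power $8/7$ by \eqref{loc3}. We write $u_\lambda=K_0*G+u'$, with $u'=K_0*(G'+P_\lambda f)$. By \eqref{K2} and \eqref{K4},
\begin{equation}\label{rem}
\|\omega u'\|_{L^\infty_t\ell^8}\lesssim\lambda^{C_1}q_\lambda,\qquad q_\lambda:=(\eps^3+\|f\|_*)\lambda^{-9(N-2)/8}.
\end{equation}
By \eqref{loc3}, multiplication by $w(t)$ has norm $O(\eps)$ from $\ell^8$ to $L^2$ and from $L^2$ to $\ell^{8/7}$. In particular,
\begin{equation}\label{Gest}
\sup_{|I|=\tau}\|\omega^{-1}G\|_{L^2(I;\ell^{8/7})}\lesssim\eps\,\tilde b_\lambda .
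\end{equation}

\underline{\emph{Step 2: localization in time.}} Let $\phi(t)=\phi_0((t-t_0)/\tau)$, where $\phi_0$ is a real Schwartz function with compactly supported Fourier transform and $\phi_0\ge1$ on $[0,1]$. Set
\[
v=R_\sigma(\phi G)=K_\sigma*(\phi G),\qquad v'=v-\phi\,(K_0*G).
\]
The function $v'$ is obtained from $G$ by the kernel
\[
(K_\sigma-K_0)(t-s)\,\phi(s)+K_0(t-s)\,(\phi(s)-\phi(t)).
\]
Here
\[
|\phi(s)-\phi(t)|\lesssim\min(1,\sigma|t-s|)\big(\jb{\sigma(s-t_0)}^{-2}+\jb{\sigma(t-t_0)}^{-2}\big),
\]
and $\int\jb t^{-11/10}\min(1,\sigma\jb t)\,dt\lesssim\tau^{-1/10}$. So \eqref{K2}, \eqref{K3}, \eqref{Gest} and the choice of $K$ give
\[
\|\omega wv'\|\lesssim\lambda^{C_1}\tau^{-1/10}\,\tilde b_\lambda=\lambda^{-1}\tilde b_\lambda .
\]
The function $v$ solves
\[
(i\partial_t+i\sigma-H)v=Lv+F,\qquad F=-Lv'+\phi\,[P_\lambda,L]\tilde u_\lambda+\phi Lu' .
\]
The commutator gains a factor $\lambda^{-1}$, so $\|(\omega w)^{-1}F\|\lesssim\lambda^{-1}\tilde b_\lambda+\tau^{1/2}\lambda^{C_1}q_\lambda$. We apply Proposition \ref{smooth} and use $\phi u_\lambda=v-v'+\phi u'$. Taking the supremum over $t_0$, we obtain
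\begin{equation}\label{rec}
b_\lambda\lesssim\lambda^{-1/2}\,\tilde b_\lambda+\lambda^Kq_\lambda .
\end{equation}

\underline{\emph{Step 3: iteration.}} Let $p=\frac98(N-2)-K$. Our choice of $N$ gives $p\ge N+C_1$. For each $\lambda_*\ge1$, the supremum over $\lambda$ of $\lambda^p(1+\lambda/\lambda_*)^{-p-K}b_\lambda$ is finite. In this supremum, the first term on the right of \eqref{rec} is absorbed above a frequency that does not depend on $\lambda_*$. Letting $\lambda_*\to\infty$, we get $b_\lambda\lesssim(\eps^2+\|f\|_*)\lambda^{-p}$. Finally, \eqref{K2}, \eqref{rem} and \eqref{Gest} give
\[
\|(u_\lambda)^\sharp\|_{L^\infty}\lesssim\lambda^{C_1}(\eps\tilde b_\lambda+q_\lambda)\lesssim(\eps^3+\|f\|_*)\lambda^{-N}.
\]
This proves Proposition \ref{boot}.\qed

\subsection{Conclusion}
\underline{\emph{Uniqueness.}} Let $H_0=H-\beta$. The difference $d$ of two solutions satisfies $|(i\partial_t-H_0)d|\lesssim\omega^2|d|$ and $d(0)=0$, and $\omega d\in L^2([0,T]\times\R^3)$. We split both $d$ and the source at $|x|=\rho$.

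For the inner parts we use \eqref{kato}. By Plancherel's theorem and \cite{kato}, it gives the retarded and the homogeneous smoothing estimates for the weight $\one_{|x|<\rho}\,\omega$. For the outer parts we use H\"older's inequality in time and the energy inequality $\|d\|_{L^\infty_tL^2_x}\lesssim\|\omega d\|_{L^2_{t,x}}$. On $[0,T]$ this yields
\[
\|\omega d\|_{L^2_{t,x}}\lesssim(\rho^{1-2a}+C_\rho T^{1/2})\|\omega d\|_{L^2_{t,x}}.
\]
Choosing $\rho$ and then $T$ small, and iterating, we get $d=0$.

\underline{\emph{Existence.}} The operator $-H$ is unitarily equivalent, by a constant matrix, to $H$ with $\nu$ replaced by $-\nu$. So it is enough to consider $t\ge0$. Take $J=2N+3$. With the formal time derivatives $u_j$ of the introduction, put
\[
\mathsf U(t)=\chi(2t)\sum_{j<J}\frac{t^j}{j!}u_j,\qquad f=\one_{t<0}\big[(i\partial_t-H)\mathsf U-\cN(\mathsf U)\big].
\]
The bracket vanishes to order $J-1$ at $t=0$. For $j<J$, the function $Hu_j$ equals $iu_{j+1}$ plus a cubic expression in $u_0,\dots,u_j$. Therefore $f$ has the regularity required in Section \ref{secesc}, and $\|f\|_*\lesssim[u_0]_J$.

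Let $C\ge1$ be the constant in Proposition \ref{boot}, and let $\eps=4C\|f\|_*$. If $\eps_*$ is small, then $\eps\le\eps_0$ and $C(\|f\|_*+\eps^3)\le\eps/2$. Consider the set of $s\in[0,1]$ for which \eqref{reg}, with source $sf$, has a global solution with $\|u\|_S\le\eps$. It contains $0$. It is closed, by Lemma \ref{lemloc} and the continuation criterion. It is open, by Proposition \ref{boot} and continuous dependence, since the equation is linear for $t\ge2/\delta$. Hence it contains $1$.

We thus have global solutions $u^\delta$ of \eqref{reg} that satisfy Lemmas \ref{lemloc} and \ref{lemflux} uniformly in $\delta$. Summing \eqref{flux2} over the cubes of a unit time slab shows that $\|\partial_t^Mu^\delta(t)\|_{L^2}\lesssim\eps\jb t$. Interpolation with \eqref{charge} gives $\|\partial_tu^\delta(t)\|_{L^2}\lesssim\eps\jb t^{1/M}$. By the equation, the same bound holds for $\|u^\delta(t)\|_{H^1}$.

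As $\delta\to0$, a subsequence converges in $L^2_{loc}(\R^4)$ to a function $u$ with the same bounds. This function vanishes for $t\le-1$ and solves $(i\partial_t-H)u=\cN(u)+f$. The bounds on its time derivatives and the equation give $u\in C_tH^1\cap C^1_tL^2$. By the uniqueness argument, $u=\mathsf U$ for $t\le0$. So $u(0)=u_0$, and for $t\ge0$ the function $u$ solves \eqref{nld} and satisfies \eqref{mainbound}.\qed

\appendix
\section{Auxiliary estimates}

\subsection{Estimates on Bessel functions}
Recall that $j_\gamma(z)=J_{2\gamma+1}(z)/z$ and $\gamma=\sqrt{l^2-\nu^2}$. We regard $l\ge1$ as a real variable.

\begin{lemma}\label{lemorder}
For every $\Sigma\ge2$ there is a function $\mu(l,\varsigma)$ such that, uniformly in $l\ge1$ and $z>0$,
\[
j_\gamma(z)=\int_\R\mu(l,\varsigma)j_l(e^\varsigma z)\,d\varsigma+O(\Sigma^{-1}),\qquad\int_\R\sup_{l\ge1}l^i|\partial_l^i\mu(l,\varsigma)|\,d\varsigma\lesssim_i\log^2\Sigma .
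\]
\end{lemma}

\begin{proof}
By \cite[6.561.14]{gr}, the Mellin transform of $j_\gamma$ is
\[
\widehat{j_\gamma}(s)=\int_0^\infty j_\gamma(z)z^{is}\frac{dz}z=2^{is-2}\frac{\Gamma(\gamma+is/2)}{\Gamma(\gamma+2-is/2)} .
\]
It is $O(\jb s^{-2})$ uniformly in $l$. In terms of the digamma function $\Gamma'/\Gamma$, the quotient $q(l,s)=\widehat{j_\gamma}(s)/\widehat{j_l}(s)$ is given by
\[
\log q=\int_0^{l-\gamma}\Big[\frac{\Gamma'}\Gamma\Big(l-x+2-\frac{is}2\Big)-\frac{\Gamma'}\Gamma\Big(l-x+\frac{is}2\Big)\Big]dx .
\]
Since $l-\gamma$ is a symbol of order $-1$, Stirling's formula gives $|\partial_l^i\partial_s^jq|\lesssim l^{-i}\jb s^{-j}$. Define $\mu$ by $\int\mu(l,\varsigma)e^{-is\varsigma}d\varsigma=q(l,s)\chi(s/\Sigma)$. The first claim follows by Mellin inversion. Integration by parts gives $l^i|\partial_l^i\mu|\lesssim\min(\Sigma,|\varsigma|^{-1}\log\Sigma,\varsigma^{-2})$, which proves the second.
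\end{proof}

\begin{lemma}\label{lemosc}
Let $\phi\in C_c^\infty(0,\infty)$, let $\lambda$ be large and let $|t|\ge\lambda$. For $p,q\ge0$ put
\[
I(p,q)=\iint_{\xi>0}\phi\Big(\frac k\lambda\Big)\chi\Big(\frac\xi{t^{36}}\Big)\Big(1+\frac2\xi\Big)^{-i\eta(k)}e^{-itE(k)+ikp(1+\xi)}J_0(kq\,s(\xi))\,d\xi\,dk .
\]
Then $|I(p,q)|\lessapprox|t|^{-3/2}$, uniformly in $p$ and $q$. The constant depends on finitely many derivatives of $\phi$.
\end{lemma}

\begin{proof}
The function $J_0(kc)$ is an average of exponentials $e^{ikc'}$, and $|E''(k)|\sim\lambda^{-3}$. So for fixed $\xi$, van der Corput's lemma bounds the integral in $k$ by $\lessapprox|t|^{-1/2}$ times the $C^1_k$ norm of the amplitude. This disposes of the part $\xi\lesssim1/|t|$, which we remove with a smooth cutoff.

Put $x=k\xi$ and $\epsilon=(\lambda t^{36})^{-1}$, and write the remaining amplitude as $e^{-\epsilon x}B(k,x)$. Then $B$ is supported in $\lambda/|t|\lesssim x\lesssim\lambda t^{36}$, and $|\partial_k^j(x\partial_x)^iB|\lesssim\log^j|t|$ for $i=0,1$. We split $B=B'+B''$ by a smooth cutoff in the variable $y$ dual to $x$, so that $B'$ contains only $|y|\le|t|/8$. We have
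\[
\int\|B''(\cdot,x)\|_{C^1}dx\lesssim|t|^{-1}\int\|\partial_xB(\cdot,x)\|_{C^1}dx\lessapprox|t|^{-1}.
\]
Hence van der Corput's lemma also disposes of $B''$.

For the other part we write $B'=\int\beta(k,y)e^{ixy}dy$. Here $\|\beta(\cdot,y)\|_{C^{40}}\lessapprox\min(t^{36},|y|^{-1})$, and so $\int\|\beta(\cdot,y)\|_{C^{40}}dy\lessapprox1$. The integral in $\xi$ is now Sommerfeld's integral. With $P=p+y+i\epsilon$,
\[
\int_0^\infty e^{ikP(1+\xi)}J_0(kq\,s(\xi))\,d\xi=\frac{ie^{ikd}}{kd},\qquad d=\sqrt{P^2-q^2},\quad\im d>0,
\]
and $|d|\ge\epsilon$. For each $y$ we are left with
\[
\frac1d\int\frac{\beta(k,y)}k\,e^{-itE(k)+ik(d-y-i\epsilon)}\,dk .
\]
If $|d|\ge|t|/8$, van der Corput's lemma bounds this by $\lessapprox|t|^{-3/2}\|\beta(\cdot,y)\|_{C^1}$, because $e^{-k\im d}$ is monotone and bounded. If $|d|\le|t|/8$, the derivative of the complex phase has modulus at least $|t|/2$. Forty integrations by parts then give $\lessapprox\epsilon^{-1}t^{-40}\|\beta(\cdot,y)\|_{C^{40}}$, which is enough.
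\end{proof}

\subsection{Estimates near the nucleus}
Let $H_0=H-\beta$. The first estimate is a scale invariant case of the Besov space bounds of Jensen and Perry \cite{jenper}. We include a direct proof.

\begin{lemma}\label{lemres}
Uniformly in $z\in\C\setminus\R$ and $\rho>0$,
\begin{equation}\label{kato}
\big\|\one_{|x|<\rho}|x|^{-a}(H_0-z)^{-1}|x|^{-a}\one_{|x|<\rho}\big\|_{L^2\to L^2}\lesssim\rho^{1-2a}.
\end{equation}
Consequently there is $r_0\in(0,1/8]$ such that, for all $v\in H^1$ supported in $|x|\le4r_0$,
\begin{equation}\label{interior}
\|\omega v\|_{L^2}\lesssim\|\omega^{-1}(H-z)v\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $a<1/2$, \eqref{kato} follows by dyadic summation from
\[
\|\one_{|x|<\rho}(H_0-z)^{-1}\one_{|x|<\rho'}\|\lesssim\sqrt{\rho\rho'} .
\]
By scaling we may take $|z|=1$. Let $\psi\in C_c^\infty(\R\setminus\{0\})$ equal $1$ near $\pm1$. The operator $(1-\psi(H_0))(H_0-z)^{-1}$ maps $H^{-1/2}$ to $H^{1/2}$, so Hardy's inequality applies to it. We write the rest as $(H_0-i)^{-1}\varphi(H_0)(H_0+i)^{-1}$, where $\varphi(E)=(1+E^2)\psi(E)/(E-z)$. Then
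\[
\varphi(H_0)=\sum_\pm\int\tilde\varphi_\pm(s)\,|H_0|^{is}\one_{\pm H_0>0}\,ds,
\]
and the Mellin transforms $\tilde\varphi_\pm$ are bounded uniformly in $z$.

Let $\mathcal G$ be the generator of dilations. By homogeneity, $\one_{\pm H_0>0}$ commutes with $\mathcal G$, and $|H_0|^{is}$ translates its spectrum by a distance $|s|$. Hence $\|\one_I(\mathcal G)\varphi(H_0)\one_{I'}(\mathcal G)\|\lesssim1$ for all unit intervals $I,I'$.

If $g$ is supported in $|x|<\rho$, then $v=(H_0+i)^{-1}g$ satisfies $\|v\|\lesssim\min(1,\rho)\|g\|$ and $\|xv\|_{H^1}\lesssim\rho\|g\|$. Summing over a partition of $\R$ into unit intervals,
\[
\sum_I\|\one_I(\mathcal G)v\|\lesssim\|v\|^{1/2}\|\jb{\mathcal G}v\|^{1/2}\lesssim\sqrt\rho\,\|g\| .
\]
This proves \eqref{kato}. For small $r_0$ the mass term can be absorbed, which gives \eqref{interior}.
\end{proof}

\begin{lemma}\label{lempoint}
If $v\in H^1$, then
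\[
\|\omega^{-1}v\|_{L^\infty}\lesssim\sup_y\big(\|v\|_{L^6(B_y)}+\|\omega^{-2}Hv\|_{L^6(B_y)}\big).
\]
\end{lemma}

\begin{proof}
Away from the origin this follows from the interior $W^{1,6}$ estimate. After a cutoff, it remains to prove that $\|r^av\|_{L^\infty}\lesssim\|r^{2a}H_0v\|_{L^6}$ for $v$ supported in the unit ball.

In each partial wave $rH_0$ acts as $r\partial_r-\mathsf A$, up to a constant rotation. Since $1-a<\sqrt{1-\nu^2}$, the matrix $(s-\mathsf A)^{-1}=(s+\mathsf A)/(s^2-\gamma^2)$ is holomorphic and bounded for $0\le\operatorname{Re}s\le1-a$, uniformly in $\kappa$. The Mellin transform of $Y$ is defined for $\operatorname{Re}s\le1/2$, because $v\in H^1$. Shifting the line to $\operatorname{Re}s=1-a$ and using H\"older's inequality, we get
\[
\|r^{a-3/2}v\|_{L^2}\lesssim\|r^{a-1/2}H_0v\|_{L^2}\lesssim\|r^{2a}H_0v\|_{L^6}.
\]
The rescaled interior estimate bounds $|v|$ on the sphere $r=\rho$ by
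\[
C\rho^{-3/2}\|v\|_{L^2(r\sim\rho)}+C\rho^{1/2}\|H_0v\|_{L^6(r\sim\rho)}\lesssim\rho^{-a}\|r^{2a}H_0v\|_{L^6}.\qedhere
\]
\end{proof}

\end{document}
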